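\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[Symbol lengths of generic algebras]{Symbol lengths of generic division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


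\maketitle

\begin{abstract}
We show that the generic algebra of degree $p^n$ and exponent $p^s$ has symbol length at least $p^{n-s}$. The bound is exact for cyclic algebras. We also prove its analogue for Milnor $K$-groups of every degree.
\end{abstract}

\section{Introduction}

Let $p$ be a prime, and let $N=p^n$ and $e=p^s$ with $1\le s\le n$. Let $k$ be a field which contains a primitive $e$-th root of unity or has characteristic $p$. A central simple algebra of exponent dividing $e$ over an extension of $k$ is Brauer equivalent to a tensor product of cyclic algebras of degree $e$ ([Me-Su], [Al]). The least number of factors is its \emph{symbol length}. We write $\len(N,e)$ for the supremum of the symbol lengths of such algebras of degree $N$, over all extensions of $k$. The symbol length problem asks for the size of this number (see [Au-Br-Ga-Vi], [Ma]).

It is known that $\len(4,2)=2$ and $\len(8,2)=4$ ([Al], [Ti1], [Am-Ro-Ti]). Tignol [Ti2] proved that $N/e$ factors suffice for a cyclic algebra when $k$ has the roots of unity. Florence [Fl] proved $\len(N,e)\le N-1$ in characteristic $p$. These upper bounds are exponential in $n$.

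The earlier lower bounds known to us are linear in $n$. Indecomposable algebras ([Am-Ro-Ti], [Ti3], [Ka1,2]) give $\len(p^n,p)\ge n+1$ for $n\ge2$, $p^n\ne 4$, and Jacob [Ja] obtained $2n-1$ for odd $p$. We prove that the growth is exponential. Let $SB(A)$ denote the Severi-Brauer variety of $A$.

\begin{thm}
Let $F_0$ be any field, and let $A$ be a central simple $F_0$-algebra whose degree and exponent are both $N$. Let $F$ be the function field of $SB(A^{\otimes e})$ and $D=A\otimes F$. Then $D$ is a division algebra of degree $N$ and exponent $e$. Suppose that, over $F$ or a finite extension of degree prime to $p$, it is Brauer equivalent to $B_1\otimes\dots\otimes B_r$, where each $B_i$ has exponent dividing $e$. Then
\[ \deg B_1+\dots+\deg B_r\ \ge\ N.\]
\end{thm}

When $A$ is the universal division algebra of degree $N$, the algebra $D$ is the usual generic algebra of degree $N$ and exponent $e$.

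\begin{corollary}
We have $\len(p^n,p^s)\ge p^{n-s}$. Moreover:

(1) If $k$ contains a primitive $e$-th root of unity, then the largest symbol length of a cyclic algebra of degree $N$ and exponent $e$ is exactly $N/e$.

(2) If $ch(k)=p$, then $N/e\le \len(N,e)\le N-1$.
\end{corollary}

For example, $\len(16,2)\ge 8$ and $\len(27,3)\ge 9$, where the bounds quoted above give $5$ in both cases.

{\bf Remark.} Thus Tignol's bound is optimal, and Florence's bound is optimal up to the factor $e$. When $ch(k)\ne p$, we do not prove any upper bound for noncyclic algebras.

The same phenomenon occurs in higher degree. Let $K_m(F)$ be the Milnor $K$-group of a field $F$. Multiplication by $d$ gives a map $K_m(F)/e\to K_m(F)/de$.

\begin{thm}
Let $m\ge 2$, and let $d\ge1$ and $e>1$ be powers of $p$. There are a finitely generated field $F$ over $\bC$ and an element $\xi\in K_m(F)/e$ with the following properties. The image of $\xi$ in $K_m(F)/de$ is a single symbol. But $\xi$ is not a sum of fewer than $d^{m-1}$ symbols in $K_m(F)/e$, even after a finite extension of degree prime to $p$.
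\end{thm}

For $d=2$, Chapman [Ch] proved that such an element is always a sum of $2^{m-1}$ symbols. Hence his bound is also optimal.

The idea comes from Yagita's work [Ya] on versal flag varieties $X$. He studies the image of the algebraic cobordism of $X$ in that of the split variety, a module over $BP^*=\bZ_{(p)}[v_1,v_2,\dots]$. A Chern class which vanishes modulo $p$ is expanded as $py(0)+v_1y(1)+\cdots$, and cycles are detected by showing that they cannot be divided by $p$ or $v_i$ inside the image. For the class of a point, the least power of $p$ which brings it into the image is the $p$-part of the torsion index.

We ask instead for the least power of $v_{m-1}$. A mod $p$ symbol in $K_m$ is split by a norm variety, whose class is essentially $v_{m-1}$. So a sum of $\ell$ symbols is split by a variety of class $v_{m-1}^{\ell}$, and the exponent of $v_{m-1}$ bounds the symbol length from below. For $m=2$ we can replace $v_1$ by the Euler characteristic of coherent sheaves, which works in every characteristic.

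Euler characteristics of subvarieties of bounded dimension appear in the degree formula of Zainoulline [Za] and in the indices of [Es-Le-Wi], [Ko]. The topological filtration of $SB(A)$ was applied to generic algebras by Karpenko [Ka1,2], who used codimension two. We use it in codimension about $N/e$. The behavior of Morava $K$-theory over function fields is studied in [La-Se]. Section 6 combines the fixed point method of Conner-Floyd and tom Dieck [Di] with the characters of Hopkins-Kuhn-Ravenel [Ho-Ku-Ra].

The paper is arranged as follows. In $\S 2$, we recall the Grothendieck group of a Severi-Brauer variety. In $\S 3$, we introduce the $v_1$-index, and in $\S 4$ we prove Theorem 1.1 and Corollary 1.2. In $\S 5$, we prepare the $BP$-theory. In $\S 6$, we bound the dimensions of splitting varieties of the versal symbol. In $\S 7$, we prove Theorem 1.3.

\section{Severi-Brauer varieties}

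Let $X$ be a smooth projective connected variety over a field $F$. Let $K(X)$ be its Grothendieck ring and $\chi:K(X)\to\bZ$ the Euler characteristic. Let $K(X)_j$ be the subgroup generated by coherent sheaves whose support has dimension at most $j$, and put $K(X)^i=K(X)_{\dim X-i}$.

Push-forward maps preserve $K(-)_j$, and flat pull-back maps preserve $K(-)^i$. We also have ([SGA6], Expos\'e 0)
\[ K(X)^i\cdot K(X)^{i'}\subset K(X)^{i+i'}.\]
The ideal $K(X)^1$ consists of the elements of rank zero, and it is nilpotent. Hence an element whose rank is prime to $p$ is invertible in $K(X)/p$.

Now let $X=SB(A)$, where $\deg A=b$. Over an algebraic closure we have $\bar X\cong\bP^{b-1}$ and
\begin{equation}
K(\bar X)\cong\bZ[x]/(x^b),\quad x=1-[\cO(-1)],\quad \chi(x^i)=1\ \ \text{for}\ 0\le i<b.
\end{equation}
The line bundle $\cO(j)$ is defined over $F$ when the exponent of $A$ divides $j$. The variety $X$ has a rational point if and only if $A$ is split. (See [Gi-Sz], Chapter 5.) The following fact is well known.

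\begin{lemma}
Let $\cF$ be a coherent sheaf on $X=SB(A)$ and $j>0$. Then $\ind(A^{\otimes j})$ divides $\chi(\bar X,\bar\cF(-j))$.
\end{lemma}
\begin{proof}
The tautological bundle $\mathcal I$ on $X$ is a sheaf of $A$-modules, and it becomes $\cO(-1)^{\oplus b}$ on $\bar X$. So $H^i(X,\cF\otimes\mathcal I^{\otimes j})$ is an $A^{\otimes j}$-module of dimension $b^j\dim H^i(\bar X,\bar\cF(-j))$ over $F$. The dimension of any finite $A^{\otimes j}$-module is a multiple of $b^j\ind(A^{\otimes j})$.
\end{proof}

\section{The $v_1$-index}

For a central simple algebra $A$, we define its \emph{$v_1$-index} by
\[ \kappa(A)=\min\{\,j\ |\ \chi(K(SB(A))_j)\not\subset p\bZ\,\}.\]
Equivalently, it is the least dimension of the support of a coherent sheaf on $SB(A)$ whose Euler characteristic is prime to $p$. Since $\chi(\cO_{SB(A)})=1$, we have $\kappa(A)\le \deg A-1$. It is clear that $\kappa(A)=0$ for a split algebra, and that $\kappa$ does not increase under field extensions.

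\begin{lemma}
Let $A,B$ be central simple $F$-algebras and $Z=SB(B)$. Then
\[ \kappa(A)\le \kappa(B)+\kappa(A_{F(Z)}).\]
\end{lemma}
\begin{proof}
Put $X=SB(A)$, $i=\kappa(A_{F(Z)})$ and $j=\kappa(B)$. Take $z\in K(Z)_j$ with $\chi(z)$ prime to $p$. Take a coherent sheaf on $X_{F(Z)}$ whose support has dimension $i$ and whose Euler characteristic $c$ is prime to $p$. Extend it to a coherent sheaf on $Z\times X$ supported on the closure of its support. We get a class
\[ w\in K(Z\times X)_{i+\dim Z}.\]
The element $u=(pr_Z)_*w\in K(Z)$ has rank $c$. So there is $u'\in K(Z)$ with $uu'=1$ in $K(Z)/p$. Since $u'z\in K(Z)^{\dim Z-j}$, we have
\[ y=w\cdot pr_Z^*(u'z)\in K(Z\times X)_{i+j}.\]
By the projection formula, $\chi(y)=\chi(uu'z)\equiv\chi(z)\ mod(p)$. Thus $(pr_X)_*y$ is an element of $K(X)_{i+j}$ whose Euler characteristic is prime to $p$.
\end{proof}

\begin{corollary}
The number $\kappa(A)$ depends only on the Brauer class of $A$. It is unchanged by finite extensions of degree prime to $p$, and
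\[ \kappa(B\otimes C)\le\kappa(B)+\kappa(C).\]
\end{corollary}
\begin{proof}
Let $Z=SB(B)$. If $A$ is equivalent to $B$, then $A_{F(Z)}$ is split, and Lemma 3.1 gives $\kappa(A)\le\kappa(B)$. By symmetry we have equality. For $A=B\otimes C$, the algebra $A_{F(Z)}$ is equivalent to $C_{F(Z)}$, and the lemma gives the stated inequality. Finally, the push-forward along a finite extension $F'/F$ preserves dimensions of supports and multiplies $\chi$ by $[F':F]$.
\end{proof}

\begin{lemma}
Let $B$ have exponent dividing $e$, where $e\ge1$ is a power of $p$. Then
\[ \kappa(B)\le (1-1/e)\ind(B).\]
\end{lemma}
\begin{proof}
We may assume that $B$ is a division algebra. Its degree $b$ is a power of $p$. If $b\le e$, then $\kappa(B)\le b-1\le b-b/e$.

Let $b>e$ and $X=SB(B)$. The line bundle $\cO(-e)$ is defined over the base field, so we have the element
\[ y=(1-[\cO(-e)])^{b/e-1}\in K(X)^{b/e-1}=K(X)_{b-b/e}.\]
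In $K(\bar X)/p$ we have $1-(1-x)^e=x^e$, and hence $y=x^{b-e}$. By (2.1), $\chi(y)\equiv1\ mod(p)$.
\end{proof}

\begin{lemma}
If $A$ has exponent $N=p^n$, then $\kappa(A)\ge N-1$.
\end{lemma}
\begin{proof}
Let $\cF$ be a coherent sheaf on $SB(A)$ with $\chi(\cF)$ prime to $p$. The function $P(j)=\chi(\bar\cF(-j))$ is a polynomial whose degree is at most the dimension of the support of $\cF$. For $0<j<N$, the index of $A^{\otimes j}$ is a nontrivial power of $p$. So $p$ divides $P(j)$ by Lemma 2.1. Therefore
\[ \sum_{j=0}^{N-1}(-1)^j\binom{N-1}{j}P(j)\equiv P(0)\not\equiv0\quad mod(p).\]
Up to sign, the sum is an $(N-1)$-st finite difference of $P$. Hence $\deg P\ge N-1$.
\end{proof}

\section{Generic algebras of degree $N$ and exponent $e$}

In this section, $A$ and $D$ are as in Theorem 1.1.

\begin{thm}
We have $\kappa(D)=N-N/e$.
\end{thm}
\begin{proof}
For a nonsplit algebra $C$ of $p$-power index, $\ind(C^{\otimes p})$ divides $\ind(C)/p$ ([Al]). Hence $\ind(A^{\otimes e})\le N/e$, and $\kappa(A^{\otimes e})\le N/e-1$. By Lemmas 3.4 and 3.1,
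\[ N-1\le\kappa(A)\le\kappa(A^{\otimes e})+\kappa(D)\le N/e-1+\kappa(D).\]
The algebra $D^{\otimes e}$ is split, so Lemma 3.3 gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
If $D$ had index less than $N$, or exponent less than $e$, then Lemma 3.3 would give $\kappa(D)<N-N/e$. So $D$ is a division algebra of exponent $e$. Given $B_1,\dots,B_r$, Corollary 3.2 and Lemma 3.3 show
\[ (1-1/e)N=\kappa(D)\le\sum_i\kappa(B_i)\le(1-1/e)\sum_i\deg B_i.\qedhere\]
\end{proof}

{\bf Remark.} The value in Theorem 4.1 can be anticipated in the manner of [Ya]. By Karpenko [Ka2], the filtration on $K(SB(D))$ is generated by Chern classes of $\cO(-1)^{\oplus N}$ and $\cO(-e)$. The first ones vanish in $K(\bP^{N-1})/p$. The second is the $e$-series of the multiplicative formal group, which is $x^e$ modulo $p$. Its powers survive only up to codimension $N/e-1$.

\begin{proof}[Proof of Corollary 1.2]
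Let $L=k(x_1,\dots,x_N)$, let $\sigma$ permute the variables cyclically, and let $F_0=L^{\sigma}(t)$. The cyclic algebra $A=(L(t)/F_0,\sigma,t)$ has degree $N$. Its exponent is $N$, because the $t$-adic valuation of a norm from $L(t)$ is divisible by $N$. The corresponding algebra $D$ is cyclic of degree $N$ and exponent $e$. If it is equivalent to a product of $\ell$ algebras of degree $e$, then $\ell e\ge N$ by Theorem 1.1. This proves all the lower bounds.

The upper bound in (2) is the theorem of [Fl]. The upper bound in (1) is the theorem of [Ti2], and we recall the argument. Write the class of a cyclic algebra over $F$ as $(\psi,b)$, with a character $\psi$ of order $N$. If $(e\psi,b)=0$, then $b=\Nm_{K/F}(z)$ for the cyclic extension $K$ of degree $N/e$ defined by $e\psi$. So $(\psi,b)=\cor_{K/F}(\psi_K,z)$, and $\psi_K$ has order $e$. By Rosset-Tate [Ro-Ta], the corestriction of a symbol is a sum of at most $[K:F]$ symbols.
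\end{proof}

{\bf Example.} Let $p=e=2$ and $ch(k)\neq2$. The Clifford invariant of a quadratic form of dimension $2\ell+2$ with trivial discriminant is a sum of $\ell$ quaternion classes. So for the algebra $D$ of degree $2^n$, every even dimensional form with trivial discriminant and Clifford invariant $[D]$ has dimension at least $2^n+2$.

\section{The Brown-Peterson theory and $v_h$-extensions}

From now on all fields contain $\bC$. We fix $m\ge2$ and put $h=m-1$.

Let $\Omega^*(-)$ be algebraic cobordism [Le-Mo], with coefficient ring $\bL\cong MU^*$. A smooth projective variety $W$ has a class $[W]\in\bL$, which is determined by its Chern numbers. Consider the ring map
\[ \varepsilon:\bL\to BP^*=\bZ_{(p)}[v_1,v_2,\dots]\to\bZ/p,\quad v_h\mapsto1,\quad v_i\mapsto0\ \ (i\ne h).\]
It vanishes on $[W]$ unless $p^h-1$ divides $\dim W$. Let
\[ K(h)(Y)=\Omega^*(Y)\otimes_{\bL,\varepsilon}\bZ/p\]
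be the Morava $K$-theory, with $v_h=1$. For $Y$ smooth and projective over $F$, we write $\deg_F:K(h)(Y)\to\bZ/p$ for the push-forward.

We use the localization theorem and the generalized degree formula ([Le-Mo], Theorems 1.2.8 and 4.4.7). For $Y$ smooth, projective and connected, they give the following facts.

(a) If $\cY\to Y$ is a morphism of smooth projective varieties, then the restriction from $K(h)(\cY)$ to the generic fiber is surjective.

(b) The kernel of the restriction $K(h)(Y)\to\bZ/p$ to the generic point is nilpotent.

(c) The $\bL$-module $\Omega^*(Y)$ is generated by classes $[W\to Y]$ with $W$ smooth, projective and connected, and $\dim W\le\dim Y$.

We call a finitely generated field extension $E/F$ a \emph{$v_h$-extension} if it has a smooth projective model $Y$ such that $\deg_F$ is nonzero on $K(h)(Y)$. This holds if $\varepsilon[Y]\neq0$. In particular, a finite extension of degree prime to $p$ is a $v_h$-extension. The next lemma is the analogue of Lemma 3.1.

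\begin{lemma}
If $E/F$ and $E'/E$ are $v_h$-extensions, then so is $E'/F$.
\end{lemma}
\begin{proof}
Take models $Z$ of $E/F$ and $Y$ of $E'/E$, and classes $z$ and $y$ on them of nonzero degree. By resolution of singularities, there are a smooth projective $F$-variety $\cY$ and a morphism $\pi:\cY\to Z$ with generic fiber $Y$. By (a), we can lift $y$ to $w\in K(h)(\cY)$. The element $u=\pi_*w$ restricts to $\deg_E(y)\ne0$ at the generic point. So it is invertible by (b). Then
\[ \deg_F(w\cdot\pi^*(u^{-1}z))=\deg_F(z)\neq0.\qedhere\]
\end{proof}

We also recall the specialization of symbols. Let $\cO$ be a regular local ring. A regular system of parameters gives a chain of discrete valuations, and hence a homomorphism from $K_m$ of the fraction field to $K_m$ of the residue field ([Gi-Sz], Chapter 7). It sends a symbol of units to its reduction. This shows the following.

\begin{lemma}
Let $b_1,\dots,b_m$ be invertible functions on a smooth connected variety $Y$. If $\{b_1,\dots,b_m\}$ is divisible by $N$ over the function field of $Y$, then it is divisible by $N$ over the residue field of every point of $Y$.
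\end{lemma}

\section{The group $(\mu_N)^m$ and the versal symbol}

Let $\Gamma=(\mu_N)^m$ act coordinatewise on $V=\bA^m_{\bC}$, with coordinates $x_i$. Put
\[ a_i=x_i^N,\quad F_0=\bC(V)^{\Gamma}=\bC(a_1,\dots,a_m),\quad \alpha=\{a_1,\dots,a_m\}\in K_m(F_0).\]
In this section, we prove the analogue of Lemma 3.4.

\begin{thm}
Let $E/F_0$ be a $v_h$-extension such that $\alpha=0$ in $K_m(E)/N$. Then $\trdeg(E/F_0)\ge N^h-1$.
\end{thm}

Let $Y$ be a model of $E/F_0$ on which $\deg_{F_0}$ is nonzero. By (c), there is a morphism $W\to Y$ with $W$ smooth, projective and connected, such that
\[ \dim W\le\dim Y,\qquad \varepsilon[W]\ne0.\]
By Lemma 5.2, $\alpha=0$ in $K_m(F_0(W))/N$. We will show $\dim W\ge N^h-1$.

Embed $W$ in $\bP^r_{F_0}$. The closure of $W_{\bC(V)}$ in $\bP^r\times V$ is stable under $\Gamma$. An equivariant resolution of this closure gives a smooth quasi-projective $\Gamma$-variety $\cW$ and a projective equivariant map
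\[ \pi:\cW\to V\]
with generic fiber $W_{\bC(V)}$. The group $\Gamma$ permutes the components of $\cW$ transitively.

\begin{lemma}
The stabilizer of every point of $\cW(\bC)$ has index divisible by $N$ in $\Gamma$.
\end{lemma}
\begin{proof}
Let $\Gamma$ act by multiplication on the torus $T=(\bG_m)^m$, with coordinates $y_i$. The quotient $\cX=(\cW\times T)/\Gamma$ is smooth and connected. The functions $b_i=y_i^N$ are invertible on $\cX$. The field $\bC(\cX)$ contains $F_0(W)$ and the elements $y_i/x_i$, and we have $b_i=a_i(y_i/x_i)^N$. Hence $\{b_1,\dots,b_m\}=0$ in $K_m(\bC(\cX))/N$.

Let $w$ be a point with stabilizer $U$. Then $(\Gamma w\times T)/\Gamma\cong T/U$ is a subvariety of $\cX$. By Lemma 5.2, the symbol vanishes in $K_m(\bC(T/U))/N$. Let $c_1,\dots,c_m$ be a basis of the character group of the torus $T/U$. The $b_i$ generate a subgroup of index $[\Gamma:U]$ in it. Since $-1$ is an $N$-th power, symbols are alternating modulo $N$. Thus
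\[ 0=\{b_1,\dots,b_m\}=\pm[\Gamma:U]\{c_1,\dots,c_m\}\quad \text{in}\ K_m(\bC(c_1,\dots,c_m))/N.\]
Taking residues $m$ times, we see that $\{c_1,\dots,c_m\}$ has order $N$ in this group.
\end{proof}

We now use Borel equivariant complex cobordism, defined by finite dimensional approximations of $B\Gamma$. By Landweber [La],
\[ MU^*_{\Gamma}(V)\cong MU^*(B\Gamma)\cong MU^*[[t_1,\dots,t_m]]/([N](t_1),\dots,[N](t_m)).\]
Here $[N](t)$ is the $N$-series of the formal group law, and the $t_i$ are the first Chern classes of the standard basis of the character group $\hat\Gamma\cong(\bZ/N)^m$. Represent $\pi_*(1)$ by a power series $f(t_1,\dots,t_m)$. Forgetting the action and restricting to a general point of $V$, we get
\begin{equation}
f(0,\dots,0)=[W].
\end{equation}

We evaluate $f$ at torsion points of a formal group of height $m$. Consider
\[ MU^*\to BP^*\to R=\bZ_p[[u_1,\dots,u_h]],\]
where $v_i\mapsto u_i$ for $i\le h$, $v_{m}\mapsto1$, and $v_i\mapsto0$ for $i>m$. The formal group over $R$ has height $m$ modulo the maximal ideal. The roots of the Weierstrass polynomial of $[N](t)$ are distinct, and they form a group $\Lambda\cong(\bZ/N)^m$ under the formal sum ([Ho-Ku-Ra], \S6).

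Let $S=R[\Lambda]$ be the ring generated by these roots in an algebraic closure of the fraction field of $R$. It is a complete local domain, finite over $R$, and $\Lambda$ lies in its maximal ideal. We have
\begin{equation}
[N](t)=(\text{unit})\cdot\prod_{\lambda\in\Lambda}(t-\lambda)\quad\text{in}\ S[[t]].
\end{equation}
A homomorphism $\phi:\hat\Gamma\to\Lambda$ defines a ring map $MU^*(B\Gamma)\to S$, which sends $c_1(\psi)$ to $\phi(\psi)$ for every $\psi\in\hat\Gamma$. We write $f(\phi)$ for the image of $f$.

\begin{lemma}
If the kernel of $\phi$ has order less than $N$, then $f(\phi)=0$.
\end{lemma}
\begin{proof}
Let $w\in\cW(\bC)$ have stabilizer $U$. By Lemma 6.2, at least $N$ characters of $\Gamma$ are trivial on $U$. So one of them, say $\psi$, satisfies $\phi(\psi)\ne0$. The function $\gamma w\mapsto\psi(\gamma)$ on the orbit extends, by averaging, to a semi-invariant function on an invariant affine neighborhood. Hence the equivariant line bundle defined by $\psi$ is trivial near the orbit.

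Finitely many such invariant open sets cover $\cW$. Let $\psi_1,\dots,\psi_q$ be the corresponding characters. Then $\prod_jc_1(\psi_j)=0$ in $MU^*_{\Gamma}(\cW)$. By the projection formula, $f\cdot\prod_jc_1(\psi_j)=0$ in $MU^*(B\Gamma)$. Thus $f(\phi)\prod_j\phi(\psi_j)=0$ in the domain $S$, and all $\phi(\psi_j)$ are nonzero.
\end{proof}

\begin{proof}[Proof of Theorem 6.1]
Let $I_h=(p,u_1,\dots,u_{h-1})\subset R$, so that $R/I_h=\bZ/p[[u_h]]$. Modulo $I_h$ we have $[p](t)=u_ht^{p^h}+\cdots$ ([Ra], Appendix A2). Iterating $n$ times, we get
\begin{equation}
[N](t)=u_h^{\nu}t^{N^h}+(\text{higher powers of }t),\qquad \nu=\frac{N^h-1}{p^h-1}.
\end{equation}
Take a prime ideal $\mathfrak q$ of $S$ lying over $I_h$. Put $\bar S=S/\mathfrak q$ and $H=\Lambda\cap\mathfrak q$. Then $H$ is a subgroup of $\Lambda$. Comparing the lowest terms of (6.2) and (6.3) in $\bar S[[t]]$, we find
\begin{equation}
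|H|=N^h,\qquad \prod_{\lambda\in\Lambda-H}\lambda=(\text{unit})\cdot u_h^{\nu}\quad\text{in}\ \bar S.
\end{equation}
The same comparison for $[p](t)$ shows that $H$ has exactly $p^h$ elements killed by $p$. Hence $H\cong(\bZ/N)^h$. Choose a basis $\lambda_1,\dots,\lambda_h$ of $H$ and put
\[ g(t)=f(\lambda_1,\dots,\lambda_h,t)\in S[[t]].\]

For $\lambda\in\Lambda-H$, let $\phi$ send the standard basis of $\hat\Gamma$ to $(\lambda_1,\dots,\lambda_h,\lambda)$. Its image is strictly larger than $H$, so its kernel has order less than $N$. By Lemma 6.3, $g(\lambda)=0$. Since $S$ is a complete local domain, $g(t)$ is divisible by $\prod_{\lambda\in\Lambda-H}(t-\lambda)$.

Put $t=0$ and reduce modulo $\mathfrak q$. The $\lambda_i$ become zero. So (6.1) and (6.4) show that the image of $[W]$ lies in $u_h^{\nu}\bar S$. The ring $\bar S$ is integral over the discrete valuation ring $\bZ/p[[u_h]]$. Hence the image of $[W]$ is divisible by $u_h^{\nu}$ already in $\bZ/p[[u_h]]$.

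On the other hand, $\varepsilon[W]\neq0$. So $\dim W=j(p^h-1)$ for some $j$, and the image of $[W]$ in $BP^*/p$ contains the monomial $v_h^j$. Any other monomial of the same degree in $v_h$ and $v_m$ has a smaller exponent of $v_h$. Therefore $u_h^j$ occurs in the image of $[W]$ in $\bZ/p[[u_h]]$. This gives $j\ge\nu$, that is, $\dim W\ge N^h-1$.
\end{proof}

\section{Norm varieties and the groups $K_m(F)/e$}

We recall the standard norm varieties of Rost. Let $\{a_1,\dots,a_m\}$ be nonzero in $K_m(F)/p$. Put $X_1=Spec\,F(a_1^{1/p})$. Inductively, let $X_i$ be a smooth projective model of the variety of pairs $(\Sigma,z)$. Here $\Sigma$ is an \'etale subscheme of degree $p$ in $X_{i-1}$, and $z$ is a function on $\Sigma$ with norm $a_i$. The variety $X_2$ is birational to the Severi-Brauer variety of the symbol $\{a_1,a_2\}$.

\begin{thm}[Rost; see {[Su-Jo], Theorem 1.21 and \S2, and [Ka-Me], \S5}]
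The variety $X_m$ is geometrically integral of dimension $p^h-1$. Its additive Chern number $s_{p^h-1}(X_m)$ is not divisible by $p^2$.
\end{thm}

The condition on the Chern number means that $[X_m]$ generates the indecomposables of $\bL_{(p)}$ in this dimension. The map $\varepsilon$ kills the decomposables of dimension $p^h-1$. Hence $\varepsilon[X_m]\neq0$.

We fix a power $N$ of $p$. A symbol over an \'etale algebra means a symbol over each of its field factors, and $\cor$ denotes the transfer in Milnor $K$-theory.

\begin{lemma}
Let $\sigma\in K_m(F)$ be any symbol. There is a smooth projective geometrically integral $F$-variety $Y$ of dimension $p^h-1$ with $\varepsilon[Y]\ne0$, such that
\[ \sigma=p\cdot\cor_{L/F(Y)}(\sigma')\quad\text{in}\ K_m(F(Y))/N\]
for an \'etale $F(Y)$-algebra $L$ of degree $p^h$ and a symbol $\sigma'$ over $L$.
\end{lemma}
\begin{proof}
First let $\sigma=\{a_1,\dots,a_m\}$ over the rational function field $\bC(a_1,\dots,a_m)$, and let $Y=X_m$. By construction, there is a chain of \'etale algebras
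\[ F(Y)=L_0\subset L_1\subset\dots\subset L_h=L,\]
each of degree $p$ over the preceding one. There are also units $z_i\in L_i$ for $1\le i\le h$, and $z_m\in L$, with
\begin{equation}
\Nm_{L_i/L_{i-1}}(z_i)=a_{m+1-i}\quad(1\le i\le h),\qquad z_m^p=a_1.
\end{equation}
Applying the projection formula $h$ times, we get
\[ \sigma=\cor_{L/L_0}\{a_1,z_h,\dots,z_1\}=p\cdot\cor_{L/L_0}\{z_m,z_h,\dots,z_1\}.\]

These data spread out over a dense open set $O\subset(\bG_m)^m$. That is, we get a smooth projective family over $O$ with geometrically integral fibers. On an open set meeting every fiber, we get a chain of finite \'etale covers and invertible functions satisfying (7.1). All fibers have the same Chern numbers.

Now let $F$ and $\sigma$ be arbitrary. Since $F$ is infinite, we can multiply the entries of $\sigma$ by $N$-th powers so that they define a point of $O(F)$. This does not change $\sigma$ modulo $N$. The fiber over that point is the required $Y$.
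\end{proof}

\begin{prop}
Let $\sigma\in K_m(F)$ be a symbol, and let $d$ divide $N$. There is a $v_h$-extension $E/F$ of transcendence degree $d^h-1$ such that
\[ \sigma=d\cdot\cor_{L/E}(\sigma')\quad\text{in}\ K_m(E)/N\]
for an \'etale $E$-algebra $L$ of degree $d^h$ and a symbol $\sigma'$ over $L$.
\end{prop}
\begin{proof}
For $d=1$, take $E=L=F$. Suppose that $(E,L,\sigma')$ is given for $d$. Apply Lemma 7.2 to $\sigma'$ over each factor of $L$, and let $Y$ be the resulting $L$-variety. The Weil restriction $Z=\Res_{L/E}(Y)$ is smooth and projective. Geometrically it is a product of $d^h$ conjugates of the fibers of $Y$. Hence it is geometrically integral of dimension $d^h(p^h-1)$, and $\varepsilon[Z]\ne0$.

By Lemma 5.1, $E'=E(Z)$ is a $v_h$-extension of $F$. Its transcendence degree is
\[ d^h-1+d^h(p^h-1)=(dp)^h-1.\]
The canonical map $Z_L\to Y$ is dominant on each component. So over $L\otimes_EE'$ we have $\sigma'=p\cdot\cor(\sigma'')$ modulo $N$, for a symbol $\sigma''$ over an \'etale algebra of degree $p^h$. The transfer is transitive and commutes with the base change $E'/E$. This proves the assertion for $dp$.
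\end{proof}

\begin{proof}[Proof of Theorem 1.3]
Put $N=de$, and let $F_0$ and $\alpha$ be as in $\S6$. By Proposition 7.3, there is a $v_h$-extension $F/F_0$ of transcendence degree $d^h-1$ with
\[ \alpha=d\xi\quad\text{in}\ K_m(F)/N\]
for some $\xi\in K_m(F)$. Thus the class of $\xi$ in $K_m(F)/e$ maps to a single symbol in $K_m(F)/de$.

Suppose that $\xi=\sigma_1+\dots+\sigma_{\ell}$ in $K_m(F')/e$, where the $\sigma_i$ are symbols and $[F':F]$ is prime to $p$. Apply Proposition 7.3, with $e$ in place of $d$, to $\sigma_1,\dots,\sigma_\ell$ in turn. We get an extension $E/F'$ of transcendence degree $\ell(e^h-1)$ over which every $\sigma_i$ is divisible by $e$. Then $\xi$ is divisible by $e$ over $E$, and so $\alpha=0$ in $K_m(E)/N$.

By Lemma 5.1, $E/F_0$ is a $v_h$-extension. Theorem 6.1 now gives
\[ d^h-1+\ell(e^h-1)\ \ge\ d^he^h-1.\]
Hence $\ell\ge d^h=d^{m-1}$.
\end{proof}

\begin{thebibliography}{Au-Br-Ga-Vi}

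\bibitem[Al]{Al} A. A. Albert, \emph{Structure of algebras}, Amer. Math. Soc. Colloq. Publ. 24 (1939).

\bibitem[Am-Ro-Ti]{ART} S. Amitsur, L. Rowen and J.-P. Tignol, Division algebras of degree 4 and 8 with involution, Israel J. Math. 33 (1979), 133--148.

\bibitem[Au-Br-Ga-Vi]{ABGV} A. Auel, E. Brussel, S. Garibaldi and U. Vishne, Open problems on central simple algebras, Transform. Groups 16 (2011), 219--264.

\bibitem[Ch]{Ch} A. Chapman, Symbol length of classes in Milnor $K$-groups, arXiv preprint (2022).

\bibitem[Di]{Di} T. tom Dieck, Actions of finite abelian $p$-groups without stationary points, Topology 9 (1970), 359--366.

\bibitem[Es-Le-Wi]{ELW} H. Esnault, M. Levine and O. Wittenberg, Index of varieties over Henselian fields and Euler characteristics of coherent sheaves, J. Algebraic Geom. 24 (2015), 693--718.

\bibitem[Fl]{Fl} M. Florence, On the symbol length of $p$-algebras, Compos. Math. 149 (2013), 1353--1363.

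\bibitem[Gi-Sz]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press (2006).

\bibitem[Ho-Ku-Ra]{HKR} M. Hopkins, N. Kuhn and D. Ravenel, Generalized group characters and complex oriented cohomology theories, J. Amer. Math. Soc. 13 (2000), 553--594.

\bibitem[Ja]{Ja} B. Jacob, Indecomposable division algebras of prime exponent, J. Reine Angew. Math. 413 (1991), 181--197.

\bibitem[Ka1]{Ka1} N. Karpenko, Torsion in $CH^2$ of Severi-Brauer varieties and indecomposability of generic algebras, Manuscripta Math. 88 (1995), 109--117.

\bibitem[Ka2]{Ka2} N. Karpenko, Codimension 2 cycles on Severi-Brauer varieties, $K$-Theory 13 (1998), 305--330.

\bibitem[Ka-Me]{KM} N. Karpenko and A. Merkurjev, On standard norm varieties, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 175--214.

\bibitem[Ko]{Ko} J. Koll\'ar, Esnault-Levine-Wittenberg indices, arXiv preprint (2013).

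\bibitem[La]{La} P. Landweber, Coherence, flatness and cobordism of classifying spaces, Proc. Adv. Study Inst. on Algebraic Topology, Aarhus (1970), 256--269.

\bibitem[La-Se]{LS} A. Lavrenov and P. Sechin, Invertible Morava motives in quadrics, arXiv:2504.20029.

\bibitem[Le-Mo]{LM} M. Levine and F. Morel, \emph{Algebraic cobordism}, Springer (2007).

\bibitem[Ma]{Ma} E. Matzri, Symbol length in the Brauer group of a field, Trans. Amer. Math. Soc. 368 (2016), 413--427.

\bibitem[Me-Su]{MS} A. Merkurjev and A. Suslin, $K$-cohomology of Severi-Brauer varieties and the norm residue homomorphism, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 1011--1046.

\bibitem[Ra]{Ra} D. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press (1986).

\bibitem[Ro-Ta]{RT} S. Rosset and J. Tate, A reciprocity law for $K_2$-traces, Comment. Math. Helv. 58 (1983), 38--47.

\bibitem[SGA6]{SGA} P. Berthelot, A. Grothendieck and L. Illusie, \emph{Th\'eorie des intersections et th\'eor\`eme de Riemann-Roch}, Lecture Notes in Math. 225 (1971).

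\bibitem[Su-Jo]{SJ} A. Suslin and S. Joukhovitski, Norm varieties, J. Pure Appl. Algebra 206 (2006), 245--276.

\bibitem[Ti1]{Ti1} J.-P. Tignol, Sur les classes de similitude de corps \`a involution de degr\'e 8, C. R. Acad. Sci. Paris 286 (1978), A875--A876.

\bibitem[Ti2]{Ti2} J.-P. Tignol, Cyclic algebras of small exponent, Proc. Amer. Math. Soc. 89 (1983), 587--588.

\bibitem[Ti3]{Ti3} J.-P. Tignol, Alg\`ebres ind\'ecomposables d'exposant premier, Adv. Math. 65 (1987), 205--228.

\bibitem[Ya]{Ya} N. Yagita, Chow rings of versal complete flag varieties, arXiv:1609.08721.

\bibitem[Za]{Za} K. Zainoulline, Degree formula for connective $K$-theory, Invent. Math. 179 (2010), 507--522.

\end{thebibliography}

\end{document}
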